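# Hot spots on simply connected surfaces: a sharp curvature condition

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be a Riemannian surface of finite area that is conformally a disc, with Gaussian curvature $K$ and second Neumann eigenvalue $\mu$. We prove that if $K\le\mu/2$, then no second Neumann eigenfunction has an interior critical point. The constant $1/2$ is optimal. In particular, the strict hot spots conjecture holds on every simply connected, nonpositively curved surface of finite area. A second criterion covers every simply connected surface with $|M|\sup K\le1.7\pi$, and a third treats mixed Dirichlet–Neumann problems. We assume no boundary regularity, and we do not assume that the eigenvalue is simple or the resolvent compact.

## 1. Introduction

Rauch's hot spots conjecture asserts that a second Neumann eigenfunction attains its extrema only on the boundary. It fails for some planar domains with holes [BW], and Freitas [F] showed that it fails for some metrics on the disc. Hatcher [H1] studied it in constant curvature, as part of the question of which geometric settings make it true. We give a sharp sufficient condition on the curvature of a simply connected surface.

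### Previous results

Classical results treat special planar domains [BB, JN, AB, JM]. Hatcher proved the conjecture for non-acute hyperbolic triangles [H1] and for large convex hyperbolic domains [H2]. Seto, Wei and Xia [SWX] treated non-acute spherical triangles of diameter at most $\pi/2$. The strongest results known to us are the following recent preprints.

* OpenAI [O] excluded interior critical points on smooth bounded simply connected planar domains.
* Bañuelos [B2] extended the strict hot spots property to Lipschitz domains, and Li [L] excluded critical points on planar Hölder domains. For rougher planar domains, Burdzy [Bu] and Bañuelos [B1] obtained a non-strict conclusion, assuming a compact resolvent and a simple eigenvalue.
* Deng, Jiang, Yang and Zou [DJYZ] excluded critical points on bounded simply connected Lipschitz domains in $\mathbb R^2$ and $\mathbb H^2$. They did the same in $\mathbb S^2$ when the closure of the domain lies in an open hemisphere and $\mu>2$.

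All of these results concern constant curvature.

### New results

A *Riemannian disc* is a smooth Riemannian surface $(M,g)$ without boundary, of finite area $|M|$, that is conformally equivalent to the open unit disc $\mathbb D$. The interior of any compact simply connected surface with nonempty boundary is an example. Put

$$
\mu=\inf_{\substack{0\ne v\in H^1(M)\\ \int_M v=0}}\frac{\int_M|\nabla v|^2}{\int_M v^2},
\qquad
\lambda=\inf_{0\neq v\in C_c^\infty(M)}\frac{\int_M|\nabla v|^2}{\int_M v^2}.
$$

A *second Neumann eigenfunction* is a real minimizer of the first quotient. One exists whenever $H^1(M)\hookrightarrow L^2(M)$ is compact, for instance on relatively compact Lipschitz domains. If $u$ has no critical point, then $\inf u<u<\sup u$ throughout $M$. This is the strict hot spots property.

**Theorem A.** *Let $u$ be a second Neumann eigenfunction of a Riemannian disc $M$. If $K\le\mu/2$ on $M$, then $u$ has no critical point in $M$.*

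**Theorem B.** *The same conclusion holds if*

$$
\sup_M K<\frac12\cdot\frac{\lambda^2+\mu^2}{\lambda+\mu}. \tag{1.1}
$$

*In particular it holds if $\sup K<(\sqrt2-1)\lambda$, however small $\mu$ is.*

**Corollary C.** *Let $M$ be any simply connected Riemannian surface of finite area. If $K\le0$, or more generally if $|M|\sup K\le1.7\pi$, then no second Neumann eigenfunction has an interior critical point.*

**Theorem D.** *The constant $1/2$ cannot be increased in Theorem A or in Theorem B. With any larger constant, the hypothesis admits a spherical cap on which a second Neumann eigenfunction attains its maximum only in the interior.*

Theorem A contains the results on absence of interior critical points in [O, L, DJYZ]. It includes all triangles, acute or not, in Hatcher's three geometries. Indeed, convex domains in an open unit hemisphere have $\mu\ge2$, by [E] and exhaustion by smooth convex domains. To our knowledge the following cases are new.

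1. Variable curvature. This includes all simply connected immersed minimal surfaces of finite area in $\mathbb R^n$. It also includes all simply connected domains of sufficiently small area in any given closed surface.
2. All simply connected domains in $\mathbb S^2$ of area at most $1.7\pi$, with no condition on $\mu$.
3. All simply connected domains of finite area in $\mathbb R^2$ or $\mathbb H^2$, however rough. In the plane this includes the classes left open in [L].

The proof also applies to mixed problems. Split $\partial\mathbb D$ into two complementary arcs $I,I'$ of positive length. Let $\lambda_I$ be the infimum of the Rayleigh quotient over functions in $H^1(M)$ whose trace vanishes on $I$. For a Lipschitz domain this is the usual first eigenvalue with Dirichlet conditions on a boundary arc and Neumann conditions on the rest.

**Theorem E.** *Let $M$ be a Riemannian disc. Suppose that $\lambda_I<\lambda_{I'}$ and that (1.1) holds with $(\mu,\lambda)=(\lambda_I,\lambda_{I'})$. Then a minimizer for $\lambda_I$ has no critical point in $M$.*

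On a simply connected Lipschitz domain with $K\le0$, Theorem E applies to every sufficiently short arc $I$. This is because $\lambda_I\to0$ as $I$ shrinks, while $\lambda_{I'}$ stays bounded away from zero. Hatcher [H3] proved this consequence for convex Euclidean domains.

We do not settle every subdomain of a hemisphere: some with area above $1.7\pi$ and $\mu<2$ are not covered. We also do not study critical points on the boundary.

### Method and credit

We use Rohleder's variational principle for gradients of eigenfunctions [R]; see [AR] for the mixed problem. The idea of testing it with boundary multiples of $\nabla u$ is due to [O], as is the use of a kernel of Lorentzian signature. The multipliers $\cos\theta$ and $\sin\theta$ appear in [DJYZ].

Those proofs reduce to systems of the form $-\Delta X=VX$. In variable curvature the gradient instead solves a system with a curved connection. Our main new tool, Proposition 2.1, treats any unitary connection whose curvature is dominated by the potential. It rests on the fact that the holomorphic and antiholomorphic sections of such a connection are orthogonal up to finite rank. The second new ingredient is an auxiliary scalar field, which uses the gap $\lambda-\mu$ to absorb positive curvature. The proofs do not depend on any of the recent preprints.

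## 2. An inequality for elliptic systems on the disc

Write $z=x_1+ix_2$ and $\mathbb D_r=\{|z|<r\}$. In this section, sections are $\mathbb C^n$-valued functions and integrals use Lebesgue measure. The Hermitian product $\langle\cdot,\cdot\rangle$ is linear in its first argument.

Let $A_1,A_2$ be smooth skew-Hermitian matrix functions on $\mathbb D$, and let $U$ be a smooth Hermitian one. Nothing is assumed about their behaviour at $\partial\mathbb D$. Put

$$
D_j=\partial_j+A_j,\qquad D_\pm=D_1\pm iD_2,\qquad L=-D_1^2-D_2^2-U,
$$

$$
q(Y)=\int\big(|D_1Y|^2+|D_2Y|^2-\langle UY,Y\rangle\big).
$$

The formal adjoint of $D_\pm$ is $-D_\mp$, and

$$
D_\pm^*D_\pm=L+P_\pm,\qquad P_\pm=U\mp i[D_1,D_2]. \tag{2.1}
$$

For a smooth scalar function $\varphi$,

$$
L(\varphi Z)=\varphi LZ-2\sum_j(\partial_j\varphi)D_jZ-(\Delta\varphi)Z. \tag{2.2}
$$

Assume that there is a continuous function $w>0$ on $\mathbb D$ such that

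* **(H1)** $P_\pm\ge w\,\mathrm{Id}$ pointwise;
* **(H2)** $q(Y)\ge\int w|Y|^2$ for all $Y\in C_c^\infty(\mathbb D;\mathbb C^n)$.

Fix $r<1$. We write $(\cdot,\cdot)_r$ for the $L^2(\mathbb D_r)$ product and for the pairing between $H^{-1}(\mathbb D_r)$ and $H^1_0(\mathbb D_r)$. By (H2) and Gårding's inequality, $q$ is coercive on $H_0^1(\mathbb D_r)$. Thus $L$ has an inverse $G_r:H^{-1}(\mathbb D_r)\to H^1_0(\mathbb D_r)$.

Define a bounded self-adjoint operator and a Hermitian form on $L^2(\mathbb D_r)$ by

$$
T_r=\mathrm{Id}+2\sum_jD_jG_rD_j,\qquad B_r(f,f')=(T_rf,f')_r .
$$

Then

$$
B_r(f,f)=\|f\|_r^2-2\sum_j(D_jf,G_rD_jf)_r=\|f\|_r^2-\sum_\pm(D_\pm f,G_rD_\pm f)_r. \tag{2.3}
$$

**Proposition 2.1.** *Assume (H1) and (H2). Let $X\not\equiv0$ be a smooth solution of $LX=0$ on $\mathbb D$ with $X(0)=0$. Then*

$$
\limsup_{r\to1}B_r(X,X)<0 .
$$

*Proof.* **Step 1: $B_r$ is negative definite on a subspace of codimension at most $n$.**

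Let $\mathcal H_\pm=\{h\in L^2(\mathbb D_r):D_\pm h=0\}$. These spaces are closed, and their elements are smooth in $\mathbb D_r$ by ellipticity. Let $\Pi_\pm$ be the orthogonal projections onto them. For $h_\pm\in\mathcal H_\pm$,

$$
(\partial_1+i\partial_2)\langle h_+,h_-\rangle=\langle D_+h_+,h_-\rangle+\langle h_+,D_-h_-\rangle=0 .
$$

So $\langle h_+,h_-\rangle$ is an integrable holomorphic function. The mean value property gives

$$
(h_+,h_-)_r=\pi r^2\langle h_+(0),h_-(0)\rangle. \tag{2.4}
$$

By (2.1) and (H1), $\|D_\mp Y\|_r^2\ge q(Y)$ on $H^1_0(\mathbb D_r)$. Hence $D_\mp H_0^1(\mathbb D_r)$ is closed in $L^2$. Its orthogonal complement is $\mathcal H_\pm$. Every $f\in L^2(\mathbb D_r)$ therefore has two orthogonal decompositions

$$
f=h_\pm+D_\mp Y_\pm,\qquad h_\pm=\Pi_\pm f,\quad Y_\pm\in H^1_0(\mathbb D_r).
$$

For $s\in H^{-1}$ and $Y\in H^1_0$ we have $(s,G_rs)_r\ge2\operatorname{Re}(s,Y)_r-q(Y)$. Take $s=D_\pm f$ and $Y=-Y_\pm$, and use (2.1) and (H1):

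$$
(D_\pm f,G_rD_\pm f)_r\ \ge\ 2\|D_\mp Y_\pm\|_r^2-q(Y_\pm)\ \ge\ \|f\|_r^2-\|h_\pm\|_r^2+\int w|Y_\pm|^2. \tag{2.5}
$$

Now suppose that $f$ lies in

$$
\mathcal N_r=\{f\in L^2(\mathbb D_r):(\Pi_+f)(0)=0\}.
$$

Then $h_+\perp h_-$ by (2.4). So $k=f-h_+-h_-$ satisfies $\|k\|_r^2=\|f\|_r^2-\|h_+\|_r^2-\|h_-\|_r^2$. From (2.3) and (2.5),

$$
-B_r(f,f)\ge\|k\|_r^2+\int w\big(|Y_+|^2+|Y_-|^2\big).
$$

Also $f=D_-Y_++D_+Y_--k$. Integration by parts and the Cauchy–Schwarz inequality now give, for $f\in\mathcal N_r$ and $\eta\in C_c^\infty(\mathbb D_r)$,

$$
|(f,\eta)_r|^2\le-B_r(f,f)\int\Big(|\eta|^2+\frac{|D_+\eta|^2+|D_-\eta|^2}{w}\Big). \tag{2.6}
$$

In particular $B_r$ is negative definite on $\mathcal N_r$. Note that the integral in (2.6) does not depend on $r$.

**Step 2: Green's sections with pole $0$ are $B_r$-null and $B_r$-orthogonal to $X$.**

For $e\in\mathbb C^n$ we have $L\big(\frac1{2\pi}\log\frac r{|z|}\,e\big)=\delta_0e+S_e$, where $S_e=O(1/|z|)$. Thus $S_e\in L^{3/2}\subset H^{-1}$. Set

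$$
\Gamma=\Gamma^r_e=\frac1{2\pi}\log\frac r{|z|}\,e-G_rS_e .
$$

Then $L\Gamma=\delta_0e$. The section $\Gamma$ is smooth on $\overline{\mathbb D}_r\setminus\{0\}$ and lies in $W_0^{1,p}(\mathbb D_r)$ for $p<2$. Moreover $x_j\Gamma\in H_0^1(\mathbb D_r)$.

Since $x_j\delta_0=0$, formula (2.2) gives $L(x_j\Gamma)=-2D_j\Gamma$. Hence $2G_rD_j\Gamma=-x_j\Gamma$, and

$$
T_r\Gamma=\Gamma-\sum_jD_j(x_j\Gamma)=-\Gamma-\sum_jx_jD_j\Gamma. \tag{2.7}
$$

The number $B_r(\Gamma,\Gamma)$ is real, and $x_j|\Gamma|^2\in W_0^{1,1}(\mathbb D_r)$. Therefore

$$
B_r(\Gamma,\Gamma)=-\frac12\int_{\mathbb D_r}\sum_j\partial_j\big(x_j|\Gamma|^2\big)=0. \tag{2.8}
$$

By (2.2) and (2.7),

$$
L\big((|z|^2-r^2)\Gamma\big)=4T_r\Gamma-r^2\delta_0e .
$$

The section $(|z|^2-r^2)\Gamma$ and its first derivatives vanish on $\partial\mathbb D_r$. Pairing with $X$ and using $LX=0$, we obtain

$$
4B_r(\Gamma,X)=r^2\langle e,X(0)\rangle=0. \tag{2.9}
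$$

**Step 3: conclusion.**

By (2.8) and Step 1, $\Gamma_e^r\in\mathcal N_r$ only if $e=0$. So the linear map $e\mapsto(\Pi_+\Gamma^r_e)(0)$ is a bijection of $\mathbb C^n$. Choose $e_r$ so that $f_r=X+\Gamma^r_{e_r}$ lies in $\mathcal N_r$. By (2.8) and (2.9),

$$
B_r(X,X)=B_r(f_r,f_r)\le0 .
$$

Suppose this quantity tends to $0$ along a sequence $r\to1$. By (2.6), $f_r\to0$ in the sense of distributions on $\mathbb D$. Then $\delta_0e_r=Lf_r\to0$, so $e_r\to0$.

Fix $\eta\in C_c^\infty(\mathbb D)$, and let $v_r=G_r\eta$ for $r$ near $1$. By (H2), $\int w|v_r|^2\le q(v_r)=(\eta,v_r)_r$, so $\int w|v_r|^2\le\int|\eta|^2/w$. Interior estimates for the equation $Lv_r=\eta$ then bound $|v_r(0)|$ independently of $r$. By Green's formula,

$$
(\Gamma_{e_r}^r,\eta)_r=\langle e_r,v_r(0)\rangle\to0 .
$$

Hence $\int\langle X,\eta\rangle=\lim\,(f_r-\Gamma^r_{e_r},\eta)_r=0$ for every $\eta$. This contradicts $X\not\equiv0$. ∎

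## 3. Vector fields on a Riemannian disc

We treat the Neumann and mixed problems together. Identify $M$ with $\mathbb D$ and write

$$
g=\rho\,|dz|^2,\qquad\rho=e^{2\sigma},\qquad K\rho=-(\partial_1^2+\partial_2^2)\sigma .
$$

The symbols $\int_M$ and $\|\cdot\|_M$ refer to Riemannian area and the corresponding $L^2$ norm.

The Dirichlet integral is conformally invariant, and a function on $\mathbb D$ with finite Dirichlet integral belongs to $H^1(\mathbb D)$. Thus $H^1(M)=H^1(\mathbb D)\cap L^2(\rho\,dx)$, and its elements have traces on $\partial\mathbb D$. Let $H_I$ be the space of real functions in $H^1(M)$ whose trace vanishes on $I$.

* In the **Neumann case**, $I=\emptyset$, $I'=\partial\mathbb D$, and $\mu,\lambda$ are as in the introduction.
* In the **mixed case**, $I,I'$ are complementary arcs, $\mu=\lambda_I$ and $\lambda=\lambda_{I'}$.

In both cases $\lambda\|a\|_M^2\le\|\nabla a\|_M^2$ for $a\in H_{I'}$. In the Neumann case this follows by approximation in $H^1_0(\mathbb D)$ and Fatou's lemma.

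Let $u\in H_I$ be a minimizer for $\mu$. Then $\mu>0$, $u$ is smooth and nonconstant, and

$$
\int_Mg(\nabla u,\nabla b)=\mu\int_Mub\qquad(b\in H_I). \tag{3.1}
$$

This section and the next prove the following statement, which contains Theorem E.

**Theorem 3.1.** *If $\mu<\lambda$ and (1.1) holds, then $u$ has no critical point.*

We assume its hypotheses until the end of Section 4.

### 3.1. Admissible fields

Let $J$ be rotation by $\pi/2$, and put $\operatorname{curl}V=-\operatorname{div}(JV)$. Represent $V=e^{-\sigma}(v_1\partial_1+v_2\partial_2)$ by $v=v_1+iv_2$. Then $J$ is multiplication by $i$, so vector fields can be multiplied by complex functions. We have

$$
\operatorname{div}V+i\operatorname{curl}V=2\rho^{-1}\partial_z(e^\sigma v). \tag{3.2}
$$

Call $V$ *admissible* if $V$, $\operatorname{div}V$ and $\operatorname{curl}V$ lie in $L^2(M)$ and

$$
\int_Mg(V,\nabla a+J\nabla b)=-\int_M(a\operatorname{div}V+b\operatorname{curl}V)\qquad(a\in H_{I'},\ b\in H_I). \tag{3.3}
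$$

The admissible fields form a real vector space containing all compactly supported $H^1$ fields. Put $W=J\nabla u$, so that $\operatorname{div}W=0$ and $\operatorname{curl}W=-\mu u$.

**Lemma 3.2.**

(a) *Every admissible field satisfies*

$$
\|V\|_M^2\le\lambda^{-1}\|\operatorname{div}V\|_M^2+\mu^{-1}\|\operatorname{curl}V\|_M^2 .
$$

(b) *Let $m\in C^\infty(\overline{\mathbb D};\mathbb C)$ be real on $\partial\mathbb D$, with $\partial_zm=0$ for $|z|\ge1/2$. Then $mW$ is admissible.*

*Proof.* We first show that $\nabla H_{I'}$ and $J\nabla H_I$ are orthogonal and have dense sum in $L^2(TM)$. In terms of one-forms, the $L^2$ product is conformally invariant. Since $|M|<\infty$, truncation shows that $H_I$ and $H_{I'}$ are dense in the corresponding subspaces of $H^1(\mathbb D)$. So for this claim we may assume $\rho=1$.

Smooth functions vanishing near $\overline I$ are dense in $H_I$, and likewise for $I'$. For such functions $\int da\wedge db=\oint a\,db=0$, which gives orthogonality.

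If $V\perp\nabla H_{I'}$, then $\operatorname{div}V=0$, so $V=J\nabla b$ with $b\in H^1(\mathbb D)$. Moreover $\oint b\,da=0$ for every smooth $a$ whose boundary values are supported in the interior of $I$. Since $I$ is an arc or empty, $b$ is constant on $I$. Subtracting this constant, we may take $b\in H_I$. This proves the claim.

(a) By (3.3), the projection of $V$ onto the closure of $\nabla H_{I'}$ has norm at most $\lambda^{-1/2}\|\operatorname{div}V\|_M$. Its projection onto the closure of $J\nabla H_I$ has norm at most $\mu^{-1/2}\|\operatorname{curl}V\|_M$; in the Neumann case, first subtract the mean from $b$. Now add the squares.

(b) The field $W$ is admissible by the orthogonality above and (3.1). By (3.2), $mW$ has square integrable divergence and curl. Condition (3.3) can be written as

$$
\operatorname{Re}\int_{\mathbb D}\partial_z\big(e^\sigma v\,\overline\psi\big)\,dx=0\qquad\text{for all }\psi=a+ib\in H_{I'}+iH_I .
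$$

Replacing $v$ by $mv$ amounts to replacing $\psi$ by $\overline m\psi$. This function again belongs to $H_{I'}+iH_I$, because $m$ is smooth on $\overline{\mathbb D}$ and real on the circle. ∎

### 3.2. An auxiliary scalar field

Since $\frac{\lambda^2+\mu^2}{\lambda+\mu}=\mu+\frac{\lambda(\lambda-\mu)}{\lambda+\mu}$, our hypotheses allow us to choose $t\ge0$ with

$$
2\sup K-\mu<2t^2<\frac{\lambda(\lambda-\mu)}{\lambda+\mu}. \tag{3.4}
$$

When $K\le0$ one may take $t=0$. The second inequality in (3.4) is equivalent to $(1-\mu/\lambda)(\lambda+2t^2)>4t^2$. Fix $\varepsilon>0$ such that

$$
(1-\mu/\lambda)(\lambda+2t^2-\varepsilon)>4t^2. \tag{3.5}
$$

For a real section $Z=(V,\phi)$ of $TM\oplus\mathbb R$, define

$$
Q(Z)=\int_M\Big((\operatorname{div}V)^2+(\operatorname{curl}V)^2-\mu|V|^2+4t\phi\operatorname{div}V+|\nabla\phi|^2+(2t^2-\varepsilon)\phi^2\Big),
$$

$$
N(Z)^2=\int_M\Big((\operatorname{div}V)^2+(\operatorname{curl}V)^2+|V|^2+|\nabla\phi|^2+\phi^2\Big).
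$$

Let $Q_r$ and $N_r$ denote the same expressions integrated over $\mathbb D_r$. The associated symmetric bilinear forms satisfy $|Q_r(Z,Z')|\le C\,N_r(Z)N_r(Z')$, with $C$ independent of $r\le1$.

**Lemma 3.3.** *Let $\phi\in H^1$ have compact support.*

(a) *If $V$ is admissible, then $Q(V,\phi)\ge0$.*

(b) *If $V\in H^1$ has compact support, then $Q(V,\phi)\ge c\,N(V,\phi)^2$, with $c>0$ independent of $V$ and $\phi$.*

*Proof.* Write $Q=Q'+Q''$, where

$$
Q'=\|\operatorname{curl}V\|_M^2+\frac\mu\lambda\|\operatorname{div}V\|_M^2-\mu\|V\|_M^2 .
$$

Lemma 3.2(a) gives $Q'\ge0$. Put $d=\|\operatorname{div}V\|_M$. Using $\|\nabla\phi\|_M^2\ge\lambda\|\phi\|_M^2$ and (3.5), we get

$$
Q''\ge\Big(1-\frac\mu\lambda\Big)d^2-4t\,d\,\|\phi\|_M+(\lambda+2t^2-\varepsilon)\|\phi\|_M^2\ge c_0\big(d^2+\|\phi\|_M^2\big)
$$

with $c_0>0$. This proves (a).

If $V$ has compact support, then $JV$ is also admissible. Lemma 3.2(a) for $JV$ gives $\|\operatorname{curl}V\|_M^2\ge\lambda\|V\|_M^2-(\lambda/\mu)d^2$. Hence

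$$
Q\ge Q'\ge(\lambda-\mu)\|V\|_M^2-(\lambda/\mu)d^2 .
$$

So $d^2$, $\|\phi\|_M^2$ and $\|V\|_M^2$ are each at most a constant times $Q$. By the definition of $Q$, the same then holds for $\|\operatorname{curl}V\|_M^2+\|\nabla\phi\|_M^2$. ∎

### 3.3. The connection

Give $TM\oplus\mathbb R$ the metric connection

$$
D_\xi(V,\phi)=\big(\nabla_\xi V+t\phi\,\xi,\ \ \xi\phi-t\,g(\xi,V)\big).
$$

On a sphere of curvature $t^2$ this is the flat connection of the ambient $\mathbb R^3$. In the components $(v_1,v_2,\phi)$ it reads $D_j=\partial_j+A_j$, where $\sigma_j=\partial_j\sigma$ and

$$
A_1=\begin{pmatrix}0&\sigma_2&te^\sigma\\-\sigma_2&0&0\\-te^\sigma&0&0\end{pmatrix},\qquad
A_2=\begin{pmatrix}0&-\sigma_1&0\\\sigma_1&0&te^\sigma\\0&-te^\sigma&0\end{pmatrix}.
$$

Direct computation gives

$$
[D_1,D_2]=\partial_1A_2-\partial_2A_1+[A_1,A_2]=\rho\,(K-t^2)\begin{pmatrix}0&1&0\\-1&0&0\\0&0&0\end{pmatrix}.
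$$

Set

$$
U=\rho\operatorname{diag}\big(\mu-K+t^2,\ \mu-K+t^2,\ \varepsilon\big),
$$

and define $L$, $q$, $P_\pm$ as in Section 2, with $n=3$. The operator $L$ has real coefficients.

**Lemma 3.4.** *Conditions (H1) and (H2) hold. If $r<1$, $Z$ is a real smooth section on $\overline{\mathbb D}_r$, and $Y\in H_0^1(\mathbb D_r)$ is real, then*

$$
Q_r(Z,Y)=(LZ,Y)_r. \tag{3.6}
$$

*The section $X=(W,0)$ satisfies $LX=0$ and $Q(X)=0$.*

*Proof.* The eigenvalues of $P_\pm$ are $\rho\mu$, $\rho(\mu-2K+2t^2)$ and $\rho\varepsilon$. By (3.4), condition (H1) holds with $w$ a small constant multiple of $\rho$.

For a real smooth compactly supported $Z=(V,\phi)$,

$$
\int_{\mathbb D}\sum_j|D_jZ|^2dx=\int_M\Big(|\nabla V|^2+2t\phi\operatorname{div}V+2t^2\phi^2+|\nabla\phi|^2-2t\,g(\nabla\phi,V)+t^2|V|^2\Big).
$$

Integrate the term $g(\nabla\phi,V)$ by parts, and use Bochner's formula

$$
\int_M|\nabla V|^2=\int_M\big((\operatorname{div}V)^2+(\operatorname{curl}V)^2-K|V|^2\big).
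$$

This gives $q(Z)=Q(Z)$. Lemma 3.3(b), applied to real and imaginary parts, now yields (H2), again with $w$ a small multiple of $\rho$.

For $Y\in C_c^\infty(\mathbb D_r)$, identity (3.6) follows by polarization, after cutting $Z$ off outside a neighbourhood of $\operatorname{supp}Y$. The general case follows by density.

For a smooth compactly supported $Y=(V,\phi)$, since $\operatorname{div}W=0$,

$$
Q(X,Y)=-\mu\int_M\big(u\operatorname{curl}V+g(J\nabla u,V)\big)=0 .
$$

Thus $LX=0$. Finally, $Q(X)=\mu^2\|u\|_M^2-\mu\|\nabla u\|_M^2=0$. ∎

## 4. Proof of Theorem 3.1

Suppose that $\nabla u(p)=0$. Choose the conformal coordinate so that $p=0$; Möbius transformations carry boundary arcs to boundary arcs. Then $X(0)=0$ and $X\not\equiv0$. By Lemma 3.4 and Proposition 2.1,

$$
\limsup_{r\to1}B_r(X,X)<0. \tag{4.1}
$$

**Step 1: test sections on $\mathbb D_r$.** For a real smooth function $\varphi$, formula (3.2) gives

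$$
Q_r(\varphi X)=Q_r(X,\varphi^2X)+\int_{\mathbb D_r}\big((\partial_1\varphi)^2+(\partial_2\varphi)^2\big)|X|^2\,dx .
$$

Take $\varphi=x_1$ and $\varphi=x_2$ and add. By (3.6), $Q_r\big(X,(|z|^2-r^2)X\big)=0$. Hence

$$
\sum_jQ_r(x_jX)=r^2Q_r(X)+2\|X\|_r^2 .
$$

Define real sections, smooth on $\overline{\mathbb D}_r$, by

$$
Z_j^r=r^{-1}\big(x_jX+2G_rD_jX\big),\qquad j=1,2 .
$$

Since $L(x_jX)=-2D_jX$, identity (3.6) gives

$$
r^2Q_r(Z_j^r)=Q_r(x_jX)-4(D_jX,G_rD_jX)_r .
$$

Summing over $j$ and using (2.3), we find

$$
\sum_jQ_r(Z^r_j)=Q_r(X)+2r^{-2}B_r(X,X).
$$

Now $Q_r(X)\to Q(X)=0$ as $r\to1$. So (4.1) implies

$$
\limsup_{r\to1}\sum_jQ_r(Z_j^r)<0. \tag{4.2}
$$

**Step 2: passage to $M$.** Fix $m_1,m_2\in C^\infty(\mathbb C;\mathbb C)$ such that

$$
m_1=\frac12\Big(\frac1{\bar z}+\bar z\Big),\qquad m_2=\frac1{2i}\Big(\frac1{\bar z}-\bar z\Big)\qquad\text{for }|z|\ge\tfrac12 .
$$

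Then $m_j=x_j$ on $\partial\mathbb D$. Put $m_j^r(z)=m_j(z/r)$, and write $mX$ for $(mW,0)$.

If $\partial_zm=0$ for $|z|\ge1/2$, then (3.2) gives $N(mX)\le C\|m\|_{C^1(\overline{\mathbb D})}$. Therefore

$$
N(m_jX)<\infty,\qquad N(m_j^rX-m_jX)\to0\quad\text{as }r\to1. \tag{4.3}
$$

The section $Y_j^r=Z_j^r-m_j^rX$ vanishes on $\partial\mathbb D_r$. Extended by zero, it is a compactly supported $H^1$ section on $M$. By Lemma 3.3(b) and (4.3),

$$
Q_r(Z_j^r)=Q_r(m_j^rX+Y_j^r)\ge c\,N(Y_j^r)^2-C\,N(Y_j^r)-C
$$

for $r$ near $1$, with constants independent of $r$. Together with (4.2), this shows that $N(Y_1^r)$ and $N(Y_2^r)$ stay bounded as $r\to1$.

The contribution of $\mathbb D\setminus\mathbb D_r$ to $Q(m_jX)$ tends to zero. Using (4.3) again, we obtain

$$
Q(m_jX+Y_j^r)=Q_r(m_jX+Y_j^r)+o(1)=Q_r(Z_j^r)+o(1).
$$

The left side is nonnegative by Lemmas 3.2(b) and 3.3(a). This contradicts (4.2). Theorem 3.1, and hence Theorem E, is proved. ∎

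## 5. Proofs of Theorems A and B and Corollary C

We return to the Neumann problem and remove the hypothesis $\mu<\lambda$. We use two classical facts about simply connected surfaces with $K\le1$; see [Bol, Ba, CF].

* **Bol's inequality.** A smoothly bounded closed disc of area $A$ and perimeter $\ell$ satisfies $\ell^2\ge A(4\pi-A)$.
* **The Faber–Krahn inequality.** If $|M|\le2\pi$, then $\lambda$ is at least the first Dirichlet eigenvalue of a cap of area $|M|$ in the unit sphere. This follows from Bol's inequality by symmetrizing compactly supported functions, so it needs no boundary regularity.

In a conformal coordinate, let $A(r)$ and $\ell(r)$ be the area and perimeter of $\{|z|<r\}$. The Cauchy–Schwarz inequality and Bol's inequality give

$$
2\pi rA'(r)\ge\ell(r)^2\ge A(r)\big(4\pi-A(r)\big). \tag{5.1}
$$

The next lemma uses Szegő's centering argument [Sz], with test functions in the spirit of Provenzano and Savo [PS]. For compact surfaces with smooth boundary, the area bound in its proof also follows from [PS].

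**Lemma 5.1.** *Let $M$ be a Riemannian disc with $\mu>0$ and $K\le\mu/2$. Then either $\mu<\lambda$, or $M$ is an open round hemisphere.*

*Proof.* Scale the metric so that $\mu=2$ and $K\le1$. The unit hemisphere has first Dirichlet eigenvalue $2$. So if $|M|<2\pi$, the Faber–Krahn inequality gives $\lambda>2$. It therefore suffices to show that $|M|\le2\pi$, with equality only for the hemisphere.

For $p\in\mathbb D$ let $\zeta_p(z)=(z-p)/(1-\bar pz)$, and let $A_p(r)$ be the area of $\{|\zeta_p|<r\}$. Define

$$
c_p(r)=1-\frac{A_p(r)}{2\pi},\qquad F_p(r)=\exp\Big(-\int_r^1c_p(s)\frac{ds}s\Big),\qquad v_p=F_p(|\zeta_p|)\frac{\zeta_p}{|\zeta_p|}.
$$

Locally uniformly in $p$ we have $A_p(r)=O(r^2)$, and hence $F_p(r)=O(r)$. Since $rF_p'=c_pF_p$, the function $v_p$ is Lipschitz on $\mathbb D$. By dominated convergence, $\Phi(p)=\int_Mv_p$ is continuous on $\mathbb D$.

With $C_0=1+|M|/2\pi$ we have $r^{C_0}\le F_p(r)\le r^{-C_0}$. For $p$ near $\partial\mathbb D$ we have $A_p(1/2)\le2\pi$, because the total area is finite. For such $p$, the function $F_p$ is increasing on $(0,1/2]$, so $F_p\le2^{C_0}$ everywhere. As $p\to p_0\in\partial\mathbb D$, we have $v_p\to-p_0$ pointwise. Thus $\Phi$ extends continuously to $\overline{\mathbb D}$, with $\Phi(p_0)=-|M|p_0$ on the circle. By degree theory, $\Phi$ has a zero $p\in\mathbb D$.

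Use $\zeta_p=re^{i\theta}$ as the coordinate and drop the subscript. Inequality (5.1) says that

$$
E(r):=-rc'(r)-\big(1-c(r)^2\big)\ge0 .
$$

The real and imaginary parts of $v=F(r)e^{i\theta}$ have mean zero. Using $\mu=2$ and $r(F^2c)'=F^2(2c^2+rc')$, we get

$$
0\le\frac1{2\pi}\int_M\big(|\nabla v|^2-2|v|^2\big)=\int_0^1F^2\big(1+c^2+2rc'\big)\frac{dr}r=1-\frac{|M|}{2\pi}-\int_0^1F^2E\,\frac{dr}r .
$$

So $|M|\le2\pi$.

If $|M|=2\pi$, then $E\equiv0$ and equality holds throughout (5.1). Equality in the Cauchy–Schwarz inequality makes $\rho$ radial. Solving the differential equation with $A(1)=2\pi$ gives $A(r)=4\pi r^2/(1+r^2)$. Hence $\rho=4/(1+r^2)^2$, which is the metric of the hemisphere. ∎

**Proof of Theorem A.** On a hemisphere $\{y_3>0\}$, the second Neumann eigenfunctions are the nonzero linear combinations of $y_1$ and $y_2$. Their critical points lie on the equator. In every other case Lemma 5.1 gives $\mu<\lambda$, so

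$$
2\sup K\le\mu<\frac{\lambda^2+\mu^2}{\lambda+\mu},
$$

and Theorem 3.1 applies. ∎

**Proof of Theorem B.** If $\mu<\lambda$, apply Theorem 3.1. If $\lambda\le\mu$, then (1.1) implies $K<\mu/2$, and Theorem A applies. The last assertion follows from

$$
\frac{\lambda^2+\mu^2}{\lambda+\mu}=(\lambda+\mu)+\frac{2\lambda^2}{\lambda+\mu}-2\lambda\ge2(\sqrt2-1)\lambda. \qquad ∎
$$

**Proof of Corollary C.** Replace $M$ by its interior, and scale so that $|M|=1.7\pi$. Then $K\le1$. By Gauss–Bonnet, $M$ is not a sphere. It is not conformally $\mathbb C$ either: otherwise (5.1) would bound $rA'(r)$ below by a positive constant for $r\ge1$, and the area would be infinite. By uniformization, $M$ is a Riemannian disc.

The cap of area $1.7\pi$ in $\mathbb S^2$ is $\{y>0.15\}$, where $y$ is the height. The function $\varphi=y^2+10y-1.52$ is positive on the closed cap. Since $\Delta\varphi=((1-y^2)\varphi')'$,

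$$
-\Delta\varphi-\tfrac52\varphi=3.5y^2-5y+1.8>0 ;
$$

the discriminant is $25-25.2<0$. By Barta's inequality, the first Dirichlet eigenvalue of the cap is at least $\inf(-\Delta\varphi/\varphi)\ge5/2$. The Faber–Krahn inequality gives $\lambda\ge5/2$. Since $\frac52(\sqrt2-1)>1$, Theorem B applies. ∎

## 6. Proof of Theorem D

Let $M_R\subset\mathbb S^2$ be the cap of radius $R<\pi$ about the north pole, so that $K=1$. As $R\to\pi$ we have $\lambda(M_R)\to0$, because a point has zero capacity.

We claim that $\mu(M_R)\to2$. The test function $y_1$ gives $\limsup\mu(M_R)\le2$. For the reverse inequality, extend normalized eigenfunctions to $\mathbb S^2$ by inversion in $\partial M_R$. This doubles their Dirichlet integrals, so by the Poincaré inequality the extensions are bounded in $H^1(\mathbb S^2)$.

Along a subsequence realizing the lower limit, they converge weakly in $H^1$ and strongly in $L^2$. The limit $u_0$ has mean zero and norm one. Lower semicontinuity on each fixed cap gives

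$$
2\le\int_{\mathbb S^2}|\nabla u_0|^2\le\liminf\mu(M_R).
$$

This proves the claim. Hence both $\mu$ and $(\lambda^2+\mu^2)/(\lambda+\mu)$ tend to $2K$. With any constant larger than $1/2$, the hypotheses of Theorems A and B therefore hold for $R$ near $\pi$.

By separation of variables, $M_R$ has a second Neumann eigenfunction $f(s)\cos k\theta$. Here $s$ is the distance from the pole, $k\ge0$ is an integer, and

$$
(f'\sin s)'=\Big(\frac{k^2}{\sin s}-\mu\sin s\Big)f,\qquad f'(R)=0,\qquad f(R)\ne0 .
$$

Suppose $k\ge1$, and normalize so that $f(R)>0$. For $R$ near $\pi$,

$$
f''(R)=\Big(\frac{k^2}{\sin^2R}-\mu\Big)f(R)>0 .
$$

So $f(s)>f(R)$ for $s$ slightly below $R$. The eigenfunction thus exceeds its boundary maximum at interior points.

Suppose $k=0$. By Courant's theorem, $f$ has exactly one zero in $(0,R)$. The function $f'\sin s$ vanishes at both endpoints and is strictly monotone on each side of that zero. So $f$ is strictly monotone, and one of $\pm f$ attains its maximum only at the pole. ∎
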